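# An embedded nonorientable minimal Lagrangian surface in $\mathbb{CP}^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oh conjectured in 1994 that $\mathbb{RP}^2$ and the Clifford torus are the only closed embedded minimal Lagrangian surfaces in $\mathbb{CP}^2$. The orientable case was recently proved by Luo, Ma and Yin. We show that the conjecture is false by constructing an embedded nonorientable example with Euler characteristic $-4$.

## 1. Introduction

Give $\mathbb{CP}^2$ the Fubini–Study metric of holomorphic sectional curvature $4$. Oh [Oh, p. 482] conjectured that every closed embedded minimal Lagrangian surface in $\mathbb{CP}^2$ is congruent to the standard $\mathbb{RP}^2$ or to the Clifford torus. The closest previous results are the following.

- Luo, Ma and Yin [LMY] proved the orientable case: an orientable example must be the Clifford torus.
- Embedded special Legendrian surfaces of large genus in $S^5$ are constructed in [SL]. They give minimal Lagrangian *immersions* into $\mathbb{CP}^2$.
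- Abreu and Gadbled [AG] obtained an embedded monotone Lagrangian surface with $\chi=-4$ by surgery on two copies of $\mathbb{RP}^2$. Their construction is symplectic and does not give minimality.

We settle the remaining, nonorientable, case of the conjecture in the negative.

**Theorem.** *There is a smooth, closed, connected, embedded minimal Lagrangian surface $L\subset\mathbb{CP}^2$ diffeomorphic to the connected sum of six real projective planes. Its area is at most $11\pi^2/6$.*

**Method.** On a Lagrangian submanifold of a nearly Kähler six-manifold, the differential of the fundamental two-form also vanishes. In a frame adapted to the diagonal torus of $SU(3)$, this becomes a single linear relation among angles. We use that relation in the nearly Kähler $S^6$ to choose six totally geodesic Lagrangians, which then serve as mirrors. A similar relation appears in Storm's study of the nearly Kähler flag manifold [St].

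For each conformal hexagon with threefold symmetry, we minimize energy among maps into $S^6$ with sides on the mirrors. The minimizer has a conjugate map with one real period. Since the three-form vanishes on the mirrors, Stokes' theorem forces the minimizer to be pseudoholomorphic whenever this period is zero (§4). The period changes sign (§5), and the resulting curve lies in $S^5$ (§6). Eight reflected copies of its Hopf projection form $L$ (§7).

Conjugation and reflection go back to Lawson [La]. Conjugates of harmonic maps into $S^6$ are studied in [MP], pseudoholomorphic curves in $S^5\subset S^6$ in [BVW], and Lagrangian boundary conditions for such curves in [Ma]. Section 6 is a Faber–Krahn type argument, and §7 adapts the Radó–Kneser nodal argument.

Besides standard linear elliptic theory, we use Hélein's theorem [Hé]: a weakly harmonic $H^1$ map from a surface to a round sphere is smooth, and hence real analytic.

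## 2. Mirrors and hexagons

Write points of $\mathbb R^7=\mathbb R\oplus\mathbb C^3$ as $Z=(t,z)$, with $z_j=x_j+iy_j$. Indices are taken mod $3$. Let $\omega(a,b)=\langle ia,b\rangle$, and let $a\wedge b$ be the complex bilinear vector product on $\mathbb C^3$. The $G_2$ form
$$\varphi=\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3)-dt\wedge\omega$$
defines, by $\varphi(A,B,\cdot)=\langle A\times B,\cdot\rangle$, the cross product
$$(\alpha,a)\times(\beta,b)=\big(-\omega(a,b),\ \overline{a\wedge b}-i(\alpha b-\beta a)\big).\tag{1}$$
It satisfies $|A\times B|\le|A||B|$. If $|Z|=1$ and $A\perp Z$, then $|Z\times A|=|A|$ and $Z\times(Z\times A)=-A$.

The form $\varphi$ vanishes on $\mathbb R\oplus\bigoplus_je^{i\theta_j}\mathbb R$ exactly when $\sum\theta_j\equiv\pi/2 \pmod\pi$. We choose
$$\theta^1=(0,\tfrac\pi3,\tfrac\pi6),\qquad\theta^2=(\tfrac\pi6,0,\tfrac\pi3),\qquad\theta^3=(\tfrac\pi3,\tfrac\pi6,0),$$
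and define the six *mirrors*
$$M_k=\mathbb R\oplus\bigoplus_je^{i\theta^k_j}\mathbb R,\qquad S_j=\{t=0,\ z_j=0\}.$$
Orthogonal reflection in any mirror $M$ sends $\varphi$ to $-\varphi$. Hence
$$\varphi|_M=0,\qquad M\times M^\perp\subset M.\tag{2}$$
The reflections in $S_j$ and $M_k$ commute. The map $C(t,z_1,z_2,z_3)=(t,z_3,z_1,z_2)$ preserves $\varphi$ and sends $S_j,M_j$ to $S_{j+1},M_{j+1}$.

Put $\xi=\theta^2-\theta^1=(\frac\pi6,-\frac\pi3,\frac\pi6)$ and $\Theta(v)=\theta^1+v\xi$.

**Lemma 1.** *Let $(t,z):[0,1]\to\mathbb R^7$ be an $H^1$ path from $M_1$ to $M_2$. Then*
$$\int|z'|^2\ge\frac{\pi^2}{36}\int|z|^2,\qquad\int|z'|^2+\frac\pi6\int\omega(z,z')\ge\frac{\pi^2}{18}\int|z|^2.\tag{3}$$
*Equality in the first inequality forces $z=(c_1e^{i\Theta_1},0,c_3e^{i\Theta_3})$ with $c_1,c_3\in\mathbb R$.*

*Proof.* The function $e^{-i\Theta_j}z_j$ is real at both ends. Reflection and Fourier expansion give
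$$z_j=\sum_{\mu\in\xi_j+\pi\mathbb Z}c_\mu e^{i(\theta_j^1+\mu v)},\qquad c_\mu\in\mathbb R.\tag{4}$$
The integrals of $|z_j|^2$, $\omega(z_j,z_j')$ and $|z_j'|^2$ are $\sum c_\mu^2$, $\sum\mu c_\mu^2$ and $\sum\mu^2c_\mu^2$. Every frequency satisfies $|\mu|\ge\frac\pi6$ and $(\mu-\frac\pi6)(\mu+\frac\pi3)\ge0$. ∎

For $\ell>0$, take three copies $R_1,R_2,R_3$ of $[0,\ell]\times[0,1]$, with oriented coordinates $(u,v)$. Glue $(0,v)\in R_j$ to $(0,1-v)\in R_{j+1}$ for $v\ge\frac12$. The result is a right-angled hexagon $H=H_\ell$. Its centre $o$ is a cone point, near which we use a conformal coordinate.

Let $s_j$ be the side $u=\ell$ of $R_j$. Let $w_k$ be the side formed by the edge $v=1$ of $R_{k+1}$ and the edge $v=0$ of $R_{k+2}$. In positive order, the sides are
$$w_1,\ s_3,\ w_2,\ s_1,\ w_3,\ s_2.$$
Thus $R_3$ lies between $w_1$ (at $v=0$) and $w_2$ (at $v=1$), and $w_j$ is opposite to $s_j$.

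Let $\kappa$ be the rotation taking $R_j$ to $R_{j+1}$. A map $Z$ is *equivariant* if $Z\circ\kappa=CZ$. We write $(\nu,T)$ for a positive orthonormal frame, with $\nu$ pointing outward along $\partial H$.

## 3. The minimizing map

Let $X$ be the space of $H^1$ maps $H\to\mathbb R^7$ that send $s_j$ into $S_j$ and $w_j$ into $M_j$ for each $j$. Set
$$E(\ell)=\inf\Big\{\int_H|\nabla Z|^2: Z\in X,\ |Z|=1\Big\}.$$

**Lemma 2.** *We have $E(\ell)\le11\pi^2/24$ for all $\ell$, and $\limsup_{\ell\to\infty}E(\ell)\le\pi$.*

*Proof.* Formulas given on $R_3$ are extended equivariantly. Put $b(v)=1-|2v-1|$ and $\xi'=\frac\pi{12}(1,0,-1)$. The path $\Theta+b\xi'$ runs linearly from $\theta^1$ to $(\frac\pi6,\frac\pi6,\frac\pi6)$ and then to $\theta^2$, so it is compatible with the gluing. In the first two cases we take $t=0$ and $z_j=r_je^{i\psi_j}$.

*Case $\ell\le\frac25$.* Let $r$ map $H$ conformally onto the positive octant of $S^2$, sending the midpoint of $w_j$ to the $j$-th basis vector. Let $\psi=\Theta+b\xi'$. Since $|\nabla\psi_j|\le\pi/3$, the energy is at most $\pi+\pi^2\ell/3<11\pi^2/24$.

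*Case $\frac25\le\ell\le2$.* Take
$$r=\Big(\sqrt{\tfrac23}\cos\beta,\ \sqrt{\tfrac13},\ \sqrt{\tfrac23}\sin\beta\Big),\qquad\beta=\frac\pi4\Big(1-\frac u\ell\Big),\qquad\psi=\Theta+e^{-3u}b\,\xi'.$$
Using $\int b'=0$, $\int b^2=\frac13$ and $\int b'^2=4$, the energy is at most
$$\pi^2\Big(\frac1{8\ell}+\frac\ell6+\frac7{432}\Big).$$
This is convex in $\ell$ and is less than $0.42\pi^2$ at both endpoints.

*Case $\ell\ge2$.* Take $Z=(\cos\alpha,\ e^{i\pi v/6}\sin\alpha,0,0)$, where $\alpha=\alpha(u)$, $\alpha(0)=0$ and $\alpha(\ell)=\pi/2$. The energy is
$$3\int_0^\ell\Big(\alpha'^2+\frac{\pi^2}{36}\sin^2\alpha\Big)du.$$
If $\alpha$ is zero on $[0,\ell-2]$ and linear on $[\ell-2,\ell]$, this equals $11\pi^2/24$. If $\sin\alpha=\operatorname{sech}\frac\pi6(\ell-u)$, cut off on $[0,1]$, it tends to $\pi$. ∎

Let $K$ be the closed cone on which $t\ge0$ and every $z_j$ lies in the sector $0\le\arg\le\pi/3$.

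**Proposition 3.** *There is a unique equivariant minimizer $Z=Z_\ell$ with values in $K$. With $V=|\nabla Z|^2$, it has the following properties.*

*(a) $\Delta Z=-VZ$, and $Z$ extends analytically across sides and corners by reflection in the mirrors. On a side with mirror $M$, we have $Z_\nu\in M^\perp$.*

*(b) In the interior, $x_j,y_j>0$, and either $t>0$ or $t\equiv0$. The function $z_j$ vanishes only on the closed side $s_j$, and there $\partial_\nu z_j\ne0$. Hence $\vartheta_j=\arg z_j$ extends smoothly to $H$.*

*(c) The form $Q(Y)=\int_H(|\nabla Y|^2-V|Y|^2)$ is nonnegative on $X$. If $Q(Y)=0$, then $Y=(Y_0,c_1z_1,c_2z_2,c_3z_3)$ with $c_j\in\mathbb R$. If also $t\not\equiv0$, then $Y_0\in\mathbb Rt$.*

*Proof.* A minimizer exists by the direct method. Replace its seven real coordinates by their absolute values. Then reflect in the ray $\arg=\pi/3$ any value of $z_j$ with larger argument. This gives a minimizer with values in $K$.

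Next take the root mean square, coordinate by coordinate, of the three maps $C^{-m}Z\circ\kappa^m$. This preserves $K$, the unit norm and the boundary conditions, and does not increase energy. The result is an equivariant minimizer.

(a) The variations $(Z+\epsilon Y)/|Z+\epsilon Y|$, with $Y\in X$ bounded, give $\int\nabla Z\cdot\nabla Y=\int V\langle Z,Y\rangle$. So the reflected map is weakly harmonic. At a corner we use the two commuting reflections. Hélein's theorem now applies.

(b) We first make an observation. Let $\zeta\not\equiv0$ satisfy the linear equation and reflection conditions of $z_j$, with $\operatorname{Re}\zeta,\operatorname{Im}\zeta\ge0$. Then both parts are positive in the interior. Indeed, both are superharmonic. If one vanished identically, then $\zeta=\partial_\nu\zeta=0$ on $w_{j+1}$, where the prescribed angle is $\pi/6$. This contradicts the Hopf lemma.

The observation applies to $z_j$, which is not identically zero by equivariance and because $|z|=1$ on $s_3$. The alternative for $t$ is the strong maximum principle.

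Near a boundary point outside the closed side $s_j$, one of $x_j$ and $\operatorname{Re}(e^{-i\theta^k_j}z_j)$ is even under the local reflections. It is therefore positive at that point. The Hopf lemma, applied to the same functions, gives $\partial_\nu z_j\neq0$ on the closed side $s_j$.

(c) The form $Q$ splits over the four components. In the $j$-th complex component, minimize $\int|\nabla\zeta|^2/\int V|\zeta|^2$. If $\zeta$ is a minimizer, so is $|\operatorname{Re}\zeta|+i|\operatorname{Im}\zeta|$. The latter is not orthogonal to the eigenfunction $z_j$, so the lowest eigenvalue is $1$. By the observation in (b), the real part of a nonzero minimizer has no interior zero. So the eigenspace is one-dimensional.

The same argument treats the real component if $t>0$. If $t\equiv0$, the competitors $(\sin\epsilon Y_0,\ z\cos\epsilon Y_0)$ give $Q(Y_0,0)\ge0$.

For uniqueness, another equivariant minimizer $Z'$ with values in $K$ has $Q(Z')=0$. So $z'=cz$ with $c\ge0$. Restricting to $s_3$ gives $c=1$, and then $t'=t$. ∎

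When taking limits with $\ell<\frac12$, we rescale lengths by $1/(2\ell)$. Then every $H_\ell$ is $H_{1/2}$ with three strips of width $1$ attached. The strips end in the $s_j$ if $\ell>\frac12$, and in the $w_j$ if $\ell<\frac12$. Near $o$ we use a fixed smooth conformal metric. Let $H_0$ and $H_\infty$ be the limits based at $o$ as $\ell\to0$ and $\ell\to\infty$.

**Lemma 4.** *In these metrics, each derivative of $Z_\ell$ is bounded independently of $\ell$. Moreover, $Z_\ell$ depends continuously on $\ell$ in $C^1$.*

*Proof.* Suppose the gradients were unbounded. Rescaling at their maxima gives a nonconstant harmonic map $Z$ into $K\cap S^6$, defined on a plane, half-plane or quadrant and satisfying the reflection conditions. Let $q$ be, respectively, any point, a boundary point or the corner.

The function $\langle Z,Z(q)\rangle$ extends evenly to a nonnegative superharmonic function on $\mathbb R^2$. It is therefore identically $1$, so $Z$ is constant, a contradiction. Elliptic estimates bound the higher derivatives.

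Stretching the coordinate $u$ shows that $E$ is continuous. Limits of minimizers are thus minimizers, and uniqueness gives continuity. ∎

## 4. The conjugate map

Since $Z\times\Delta Z=0$, there is a map $W=(W_0,W_1,W_2,W_3):H\to\mathbb R\oplus\mathbb C^3$ with
$$W_u=-Z\times Z_v,\qquad W_v=Z\times Z_u.\tag{5}$$
Equivalently, $W_T=Z\times Z_\nu$. By (2), along each side $W_T$ lies in the corresponding mirror.

In particular, $W_0$ and $W_j$ are constant on $s_j$. The difference $W_0\circ\kappa-W_0$ is constant, and it is zero because $\kappa^3=1$. We may therefore normalize $W$ by requiring $W_0=W_j=0$ on $s_j$ for all $j$. Then $W$ is equivariant.

For $k\ne j$ the side $w_k$ meets $s_j$, so $W_j\in e^{i\theta^k_j}\mathbb R$ on $w_k$. The only remaining obstruction to $W\in X$ is the *period*
$$P(\ell)=\operatorname{Im}W_1\big|_{w_1}.$$
It is continuous in $\ell$ by Lemma 4.

**Proposition 5.** *If $P(\ell)=0$, then $Z_v=Z\times Z_u$.*

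*Proof.* The map $Y=W-Z$ lies in $X$. By (5), $Y_u\perp Z$ and $Z\times Y_u=-Y_v$. Hence $2\varphi(Z,Y_u,Y_v)=-|\nabla Y|^2$.

By (2), the one-form $\varphi(Z,Y,dY)$ vanishes along $\partial H$. Stokes' theorem gives
$$\int|\nabla Y|^2=\int\big(\varphi(Z_u,Y,Y_v)-\varphi(Z_v,Y,Y_u)\big)\le\int|Y||\nabla Z||\nabla Y|\le\frac12\int\big(V|Y|^2+|\nabla Y|^2\big).$$
Thus $Q(Y)\le0$. Proposition 3(c) and equivariance give $W=(W_0,cz)$ for some real $c$.

To find the sign of $c$, consider the corner $w_1\cap s_3$. There
$$t=0,\qquad z=(r_1,r_2e^{i\pi/3},0),\qquad z_u=(0,0,-\lambda e^{i\pi/6}),$$
with $r_1,r_2,\lambda>0$. The equation $cz_v=\overline{z\wedge z_u}+it_uz$ yields
$$c\,\partial_v(\vartheta_1-\vartheta_2)=\lambda\Big(\frac{r_2}{r_1}+\frac{r_1}{r_2}\Big)>0.$$
At this corner $\vartheta_1-\vartheta_2$ takes its least possible value $-\pi/3$, so its $v$-derivative is nonnegative. Hence $c>0$.

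If $t\not\equiv0$, then $W_0=c_0t$, and $0=\langle Z,dW\rangle=(c_0-c)\,t\,dt$. So $W=cZ$.

If $t\equiv0$, then (1) and (5) show that $c\,dz$ is orthogonal to $iz$. So $\omega(z,dz)=0$, which gives $dW_0=0$. Again $W=cZ$.

Finally, $|dW|=|dZ|$ gives $c=1$. ∎

## 5. The period changes sign

In both proofs below we start with an arbitrary sequence of values of $\ell$ and pass to subsequences freely.

**Proposition 6.** *$P(\ell)<0$ for small $\ell$.*

*Proof.* **Step 1: $|\nabla Z_\ell|\to0$ at points whose distance from $o$ tends to infinity.** By symmetry, take the points in the strip ending in $w_1$. A limit based at them has finite energy and is defined on a strip or half-strip.

The function $x_1$ is even across $s_2$, $s_3$ and $w_1$. So it extends to a bounded superharmonic function on the plane, and is constant. Thus $V\equiv0$ or $x_1\equiv0$.

In the second case $z_1\equiv0$, because the limit takes values in $K$. The two long sides then map into orthogonal subspaces, which forces infinite energy. So $V\equiv0$.

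Let $Z^0$ be the limit on $H_0$, with energy density $V^0$. As in Proposition 3(b), $x^0_j>0$ off $s_j$ and $\partial_\nu x_j^0<0$ on $s_j$. On the other two boundary lines, $\partial_\nu x^0_j=0$.

**Step 2: $t\equiv0$ for small $\ell$.** Otherwise consider $t/\max t$. By Step 1, any limit based at points diverging from $o$ is bounded and harmonic, and vanishes on the long sides. On a half-strip it is also even across the end. Such a limit is zero.

So the maximum points stay at bounded distance from $o$. We obtain a positive solution of $\Delta\tau=-V^0\tau$ on $H_0$, with $\tau=0$ on the boundary and $\tau,\nabla\tau\to0$ in the ends. Green's identity gives $\int_{s_2\cup s_3}x_1^0\,\partial_\nu\tau=0$, contradicting the Hopf lemma.

**Step 3: the limit of $y_j$.** Put $\delta=y_1(o)/x_1(o)>0$. By the interior and boundary Harnack inequalities, $y_j/\delta$ converges locally smoothly to a nonnegative function $g\,x^0_j$. This function satisfies the same linear boundary problem as $x_j^0$. So $g$ is smooth, $g(o)=1$, and $\operatorname{div}((x_j^0)^2\nabla g)=0$ with zero boundary flux.

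Testing with $\chi^2/(1+g)$, where $\chi$ has compact support, gives
$$\int\chi^2(x_j^0)^2|\nabla\log(1+g)|^2\le4\int|\nabla\chi|^2.$$
Long linear cutoffs in the strips make the right side arbitrarily small. Hence $y_j/\delta\to x_j^0$.

**Step 4: the sign.** By (1), (5) and Steps 2–3, $\operatorname{Im}W_1/\delta\to-2B$, where
$$B_T=x_2^0\,\partial_\nu x_3^0-x_3^0\,\partial_\nu x_2^0,\qquad B|_{s_1}=0.$$
By Step 1, $B\to0$ in the end between $s_1$ and $s_2$. Along $s_2$, starting from that end, $B_T=-x_3^0\,\partial_\nu x_2^0>0$. So at a fixed point $p\in s_2$ we have $\operatorname{Im}W_1(p)<0$ for small $\ell$.

On $s_2\subset H_\ell$ we have $(W_1)_T=\overline{z_3\,(-\partial_\nu z_2)}$. Both factors under the bar have argument in $[0,\pi/3]$. Hence $\operatorname{Im}W_1$ is nonincreasing from $p$ to $w_1$, and $P(\ell)<0$. ∎

**Proposition 7.** *$P(\ell)>0$ for large $\ell$.*

*Proof.* Write $k=\pi/6$.

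**Step 1: the energy density.** A limit based at $s_3$ is defined on the half-strip $x=\ell-u\ge0$. By Lemma 2 and symmetry, its energy is at most $\pi/3=2k$.

Define $\alpha(x)\in[0,\pi/2]$ by $\cos\alpha=\|t\|_{L^2(dv)}$ and $\sin\alpha=\|z\|_{L^2(dv)}$. By (3), the energy is at least
$$\int_0^\infty(\alpha'^2+k^2\sin^2\alpha)\,dx\ \ge\ 2k\int_0^\infty|\alpha'|\sin\alpha\,dx\ \ge\ 2k.$$
Here we used $\alpha(0)=\pi/2$ and $\liminf_{x\to\infty}\alpha=0$, which holds because the energy is finite.

So equality holds throughout. It follows that $\sin\alpha=\operatorname{sech}kx$, that $t_v=0$, and that each cross-section has the form given in Lemma 1. The energy density is then independent of $v$, and equals
$$V_*(x)=2k^2\operatorname{sech}^2kx.$$

The three limits at the sides $s_j$ use all the available energy. So every limit based at points diverging from these sides is constant. Consequently,
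$$\sup_{u\ge1}|V-V_*(\ell-u)|\to0.\tag{6}$$
On $H_\infty$ the limit is a point of $M_1\cap M_2\cap K\cap S^6$, so it is $(1,0)$.

**Step 2: two components do not grow.** On $R_3$, for $u\ge1$, put
$$m_j(u)=\int_0^1\operatorname{Re}(e^{-i\Theta_j}z_j)\,dv.$$
The integrand is at least $|z_j|/2$. Integrating by parts with the reflection conditions gives
$$m_j''=\int_0^1(\xi_j^2-V)\operatorname{Re}(e^{-i\Theta_j}z_j)\,dv.$$
For large $\ell$, (6) gives $m_2''\ge0$. Since $m_2'(\ell)=0$, the function $m_2$ is nonincreasing.

Similarly, $m_3''\ge-V_*m_3$ and $m_3(\ell)=0$. The function $g=\tanh k(\ell-u)$ solves $g''=-V_*g$. So $m_3'g-m_3g'$ is nondecreasing and vanishes at $\ell$. Hence $m_3'g\le m_3g'\le0$, and $m_3$ is also nonincreasing.

**Step 3: the sign.** Put $\delta=|z_1(o)|$, which tends to $0$. By Harnack's inequality, $z_1/\delta$ converges on $H_\infty$ to a nowhere vanishing harmonic function $\zeta$. It takes values in the sector and satisfies the reflection conditions.

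By equivariance, $z_1$ on $R_1$ and $R_2$ corresponds to $z_3$ and $z_2$ on $R_3$. Step 2 therefore bounds the $L^1$ norms of $\zeta$ on the cross-sections of $R_1$ and $R_2$. Its Fourier coefficients in (4) are bounded solutions of $c_\mu''=\mu^2c_\mu$ with $|\mu|\ge k$. So $\zeta$ and $\nabla\zeta$ decay exponentially in these two ends.

By (1) and (5), $W_1/\delta$ converges to a function $\widehat W$ with $\widehat W_T=-i\,\partial_\nu\zeta$. The additive constants stay bounded because $W_1$ maps $w_2$ and $w_3$ into the distinct lines $e^{i\pi/6}\mathbb R$ and $e^{i\pi/3}\mathbb R$. For the same reason, $\widehat W\to0$ in the end $R_1$.

On $w_3$, the Hopf lemma applied to $\operatorname{Im}(e^{-i\pi/3}\zeta)\le0$ gives $\partial_\nu\zeta=ie^{i\pi/3}|\partial_\nu\zeta|\ne0$. The side $w_3$ runs from the end $R_1$ to the end $R_2$, and the other side of $R_2$ is $w_1$. Therefore
$$\lim\frac{P(\ell)}\delta=\sin\frac\pi3\int_{w_3}|\partial_\nu\zeta|>0.\qquad∎$$

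From now on, **fix $\ell$ with $P(\ell)=0$**. By Proposition 5, $Z$ is weakly conformal and $Z_T=Z\times Z_\nu$.

## 6. The curve lies in $S^5$

**Proposition 8.** *$t\equiv0$.*

*Proof.* Suppose that $t>0$ in the interior. We use the metric induced by $Z$, whose isolated degenerate points are critical points of $t$. Then $\Delta t=-2t$, and the total area is
$$A=E(\ell)/2\le11\pi^2/48<2.27.\tag{7}$$

By analyticity, $t$ has finitely many critical values. For a regular value $c\in(0,\max t)$, the level set $\Gamma=\{t=c\}$ consists of loops and of arcs ending on the sides $w_k$. Define
$$a(c)=\operatorname{Area}\{t>c\},\qquad\Phi(c)=\int_\Gamma|\nabla t|=2\int_{\{t>c\}}t,\qquad q=\frac\Phi c,$$
and put $\Lambda=-a'\Phi$. By the coarea formula and Cauchy–Schwarz, $\Lambda\ge|\Gamma|^2$, where $|\Gamma|$ is the length. We claim that
$$\Lambda\ge\min\Big\{\frac{3\pi a}2,\ \frac{\pi q}2,\ \frac{\pi^2}2\Big\}.\tag{8}$$

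*Case 1: some component of $\Gamma$ joins two different sides.* By symmetry, there are components joining $w_1$ to $w_2$. Let $\gamma$ be the one closest to $s_3$, oriented from $w_1$ to $w_2$. Its normal $\nu$ points into the region adjacent to $s_3$, where $t<c$.

The first component of $Z_\nu=-Z\times Z_T$ gives $\omega(z,z_T)=t_\nu=-|\nabla t|$. Put $\Phi_\gamma=\int_\gamma|\nabla t|$ and parametrize $\gamma$ with constant speed. The second inequality in (3) becomes
$$|\gamma|^2\ge\frac\pi6\Phi_\gamma+\frac{\pi^2}{18}(1-c^2).$$
The three rotations of $\gamma$ are distinct, so $-a'\ge3|\gamma|^2/\Phi_\gamma$ and $\Phi\ge3\Phi_\gamma$. Hence
$$\Lambda\ge\frac\pi2\Phi+\frac{\pi^2}2(1-c^2)\ge c\,\frac{\pi q}2+(1-c)\frac{\pi^2}2,$$
which implies (8).

*Case 2: there is no such component.* Each component $\gamma$ then bounds a disc $D$ disjoint from the $s_j$, either alone or together with a segment of one side $w_k$. The maximal such discs are disjoint. They cover $\{t>c\}$, because their complement is connected, contains the $s_j$ and misses $\Gamma$.

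Since $Z_u\times Z_v=|Z_u|^2Z$, every constant unit vector $p$ satisfies
$$2\int_D\langle Z,p\rangle=\int_{\partial D}\varphi(p,Z,dZ).$$
By Wirtinger's inequality, the integral of $\varphi(p,Z,dZ)$ over any closed curve of length $l$ in $\mathbb R^7$ is at most $l^2/(2\pi)$.

If $\gamma$ is a loop, take $p=\frac12(1,e^{i\pi/6},e^{i\pi/6},e^{i\pi/6})$. Then $\langle Z,p\rangle\ge\sqrt3/4$, so
$$|\gamma|^2\ge\sqrt3\,\pi\operatorname{Area}D\ge\tfrac{3\pi}2\operatorname{Area}D.$$

If $\gamma$ ends on $w_k$, take $p=\frac12(1,e^{i\theta^k_1},e^{i\theta^k_2},e^{i\theta^k_3})\in M_k$. Then $\langle Z,p\rangle\ge\frac14$, and the segment of $w_k$ contributes nothing by (2). Doubling $Z(\gamma)$ by reflection gives $|\gamma|^2\ge\frac\pi2\operatorname{Area}D$. These discs occur in disjoint triples, and for each triple
$$(3|\gamma|)^2\ge\tfrac{3\pi}2\cdot3\operatorname{Area}D.$$
Summing over loops and triples gives $|\Gamma|^2\ge3\pi a/2$. This proves (8).

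Now regard $q$ as a function of $a\in(0,A)$. It is continuous and piecewise smooth. We have $q/a\to2$ as $a\to0$, and $q\to\infty$ as $a\to A$. Since $\Phi'=2ca'$, (8) gives
$$\frac{dq}{da}=2+\frac{q^2}\Lambda\le2+\max\Big\{\frac{2q^2}{3\pi a},\ \frac{2q}\pi,\ \frac{2q^2}{\pi^2}\Big\}.$$

The first entry of the maximum can be dropped. For $a\ge\pi/3$ it is at most the third entry. For $a\le\pi/3$, as long as $q\le3a$, the maximum equals $2q/\pi$, and so
$$q\le\pi(e^{2a/\pi}-1)<3a.$$
The last inequality follows from convexity and $e^{2/3}<2$. Thus $q<3a$ persists throughout this range.

Integrating, we obtain
$$A\ge\int_0^\pi\frac{dq}{2+2q/\pi}+\int_\pi^\infty\frac{dq}{2+2q^2/\pi^2}=\frac\pi2\log2+\frac{\pi^2}8>2.32.$$
This contradicts (7). ∎

## 7. Reflection and embeddedness

We now have a harmonic map $z:H\to S^5$ with
$$\omega(z,dz)=0,\qquad z_v=\overline{z\wedge z_u}.$$
Wherever $dz\neq0$, the moving frame $(z,z_u/|z_u|,z_v/|z_v|)$ lies in $SU(3)$. At such points $z$ is a minimal Legendrian immersion, so its Hopf projection $[z]$ is a minimal Lagrangian immersion.

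### The closed surface

The reflections in $S_j$ and $M_k$ induce isometries of $\mathbb{CP}^2$:
$$\rho_j:\ z_j\mapsto-z_j,\qquad\sigma_k:\ (z_j)_j\mapsto(e^{2i\theta_j^k}\bar z_j)_j.$$
We have $\sigma_1\sigma_2=e^{-i\pi/3}\operatorname{diag}(1,-1,1)$ on $\mathbb C^3$. So on $\mathbb{CP}^2$ we have $\sigma_j\sigma_{j+1}=\rho_{j+1}$, and the six reflections generate
$$G=\langle\sigma_1,\sigma_2,\sigma_3\rangle\cong(\mathbb Z/2)^3.$$

Let $L$ be the quotient of $G\times H$ in which $(\gamma,p)$ is identified with $(\gamma\sigma_k,p)$ for $p\in w_k$, and with $(\gamma\rho_j,p)$ for $p\in s_j$. This is a closed connected surface with $8$ faces, $24$ edges and $12$ vertices, so $\chi(L)=-4$. It is nonorientable, because $\rho_1\rho_2\rho_3=1$ is a relation of odd length among the side reflections.

By Proposition 3(a), the map
$$\iota:L\to\mathbb{CP}^2,\qquad\iota(\gamma,p)=\gamma[z(p)],$$
is smooth. Its area is $4E(\ell)\le11\pi^2/6$. It remains to show that $\iota$ is an injective immersion.

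### Six nonnegative eigenfunctions

Using unit representatives, define real functions $g_j,f_j$ on $\mathbb{CP}^2$ by
$$h_j=g_j+if_j=e^{i\pi/6}\,\bar z_jz_{j+1}.$$
On $H$, unitarity of the moving frame and $\Delta z=-Vz$ give
$$\Delta h_j=-3Vh_j.\tag{9}$$
The element $\sigma_1^{e_1}\sigma_2^{e_2}\sigma_3^{e_3}$ acts by
$$g_j\mapsto(-1)^{e_j}g_j,\qquad f_j\mapsto(-1)^{e_{j+1}+e_{j+2}}f_j.\tag{10}$$

The argument $\phi_j=\frac\pi6+\vartheta_{j+1}-\vartheta_j$ of $h_j$ is smooth on $H$ and is at most $\pi/2$. It equals $\pi/2$ on $w_j$ and $0$ on the other two sides $w_k$.

By (9), $\operatorname{div}(|h_j|^2\nabla\phi_j)=0$. The flux vanishes on each $s_k$, since there $h_j=0$ or $\partial_\nu h_j=0$. Testing with $\min(\phi_j,0)$ gives $\phi_j\ge0$. Thus $f_j,g_j\ge0$ on $H$, and none of these functions vanishes identically.

By reflection and the strong maximum principle, each of them is positive at a point exactly when it is even across all sides through that point. This gives the following table.

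| Stratum of $H$ | Positive functions | Subgroup of $G$ fixing them |
|---|---|---|
| interior | all six | trivial |
| open side $w_j$ | $f_j,\ g_{j+1},\ g_{j+2}$ | $\langle\sigma_j\rangle$ |
| open side $s_{j+2}$ | $f_j,\ g_j$ | $\langle\rho_{j+2}\rangle$ |
| corner $w_j\cap s_{j+2}$ | $f_j$ | $\langle\sigma_j,\rho_{j+2}\rangle$ |
| corner $w_{j+1}\cap s_{j+2}$ | $g_j$ | $\langle\sigma_{j+1},\rho_{j+2}\rangle$ |

Suppose that $\gamma[z(p)]=[z(p')]$. By (10) and nonnegativity, $\gamma$ fixes each of the six functions that is positive at $p$. By the table, $p$ and $p'$ lie in the same stratum, and $\gamma$ lies in the group generated by the reflections in the sides through $p$. In particular, $[z(p)]=[z(p')]$.

So it suffices to prove that $[z]$ is an immersion and is injective on each stratum.

**Lemma 9.** *Let $F$ be a real linear combination of the $f_j$ and $g_j$, and let $U$ be a component of $\{F\ne0\}\subset H$. Then $U$ meets $\partial H$. If $e$ is one of the open sides $w_1,s_3$ and $F$ is even across $e$, then $U$ meets $\partial H\setminus e$.*

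*Proof.* The function $f_1$ is a positive solution of (9), with Neumann conditions on $w_1\cup s_3$ and Dirichlet conditions on the other four sides. So it is the first eigenfunction of this mixed problem. That is, the form $\int(|\nabla\eta|^2-3V\eta^2)$ is nonnegative on functions vanishing on those four sides, with null space $\mathbb Rf_1$.

If either assertion failed, $F\cdot1_U$ would be a nonzero null vector vanishing on $w_1$ or on $s_3$. This is impossible, since $f_1>0$ on both open sides. ∎

### The interior

Let $B_j$ be the open boundary arc formed by $w_j$, $s_{j+2}$ and their common corner. On $\partial H$, the function $f_j$ is positive exactly on $B_j$.

Let $F=\sum\lambda_jf_j$ with $(\lambda_j)\neq0$. By Lemma 9, every component of $\{F\ne0\}$ contains some $B_j$. After changing the sign of $F$ if necessary, at most one $\lambda_j$ is negative. Then $\{F<0\}$ is connected or empty.

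Suppose that $F=dF=0$ at an interior point $p$. Near $p$ there are at least four nodal sectors of alternating sign. Join two negative sectors to form a simple closed curve in the interior, contained in $\{F<0\}\cup\{p\}$. It encloses a component of $\{F>0\}$, contradicting Lemma 9.

So no such $F$ has a critical zero in the interior. This means that
$$n=\frac{(f_1,f_2,f_3)}{f_1+f_2+f_3}$$
is a local diffeomorphism from the interior to an affine plane. Since $n$ factors through $[z]$, the map $[z]$ is an immersion there.

Now suppose that $n(p)=n(p')$. Choose $\lambda>0$ such that $F=f_1-\lambda f_2$ vanishes at both points. By Lemma 9, the sets $\{F>0\}$ and $\{F<0\}$ are both connected.

The interior zero set of $F$ is a properly embedded one-manifold in an open disc, and each of its components separates the disc. It is therefore connected. The map $n$ sends it locally injectively into a line, and hence injectively. Thus $p=p'$.

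### The boundary

On the closed side $s_j$ we have $\partial_\nu z_j\ne0$. On the closed side $w_j$, the Hopf lemma gives $\partial_\nu y_j\ne0$, where we use even reflection at the endpoints. Since $z$ is conformal and horizontal, $[z]$ is an immersion along $\partial H$.

By symmetry, it remains to prove injectivity on the open sides $w_1$ and $s_3$. Let $p_0$ be their common corner, and let
$$(e,e',g)=(w_1,s_3,g_3)\quad\text{or}\quad(s_3,w_1,g_1).$$
The function $g$ is even across $e$, positive on $e$, and zero on $e'\cup\{p_0\}$. So $f_1/g$ is analytic on $e$ and tends to infinity at $p_0$. We claim that it is nondecreasing towards $p_0$.

Otherwise there are points $p_1,p_2,p_0$, in this order along $e$, and a number $\lambda>0$ such that $F=f_1-\lambda g$ satisfies $F(p_1)>0>F(p_2)$. We have $F>0$ on $e'\cup\{p_0\}$ and $F\le0$ on the other four closed sides.

By Lemma 9, an arc in $\{F>0\}$ joins $p_1$ to $e'$ through the interior. This arc separates $p_2$ from the other four sides. So the component of $\{F<0\}$ containing $p_2$ meets $\partial H$ only in $e$, contradicting Lemma 9.

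Thus $f_1/g$ is monotone, analytic and nonconstant on $e$, and hence injective. It factors through $[z]$, so $[z]$ is injective on $e$.

Therefore $\iota$ is an injective minimal Lagrangian immersion of the closed nonorientable surface $L$ with $\chi(L)=-4$. This proves the Theorem. ∎
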